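\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Differentiability of the log-log blow-up time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The data leading to log-log blow-up for the mass-critical non-linear Schr\"odinger equation near the ground state mass form an open subset of $H^1$, on which the blow-up time is known to be continuous. We prove, in dimensions one and two, that it is continuously differentiable and has no critical points. For smooth data, the time and the point of blow-up have derivatives of all orders. We also show that every log-log singularity is shared, up to an error which vanishes in $H^1$ at a polynomial rate, by exactly one solution of each energy.
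\end{abstract}

\maketitle

\section{Introduction}

A laser beam of sufficient power collapses after travelling a finite distance in a Kerr medium. The standard model for this is the mass-critical non-linear Schr\"odinger equation
\begin{equation}\label{nls}
 iu_t+\Delta u+N(u)=0,\qquad N(u)=|u|^{4/d}u,\qquad u(0)=u_0\in H^1(\R^d),
\end{equation}
where $t$ is the distance along the beam. Throughout, $d\in\{1,2\}$, $p=1+4/d$ and $q=p+1$. The flow conserves the mass $\|u\|_2^2$ and the energy
\[
 E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac1q\|u\|_q^q .
\]
Let $Q$ be the ground state, that is, the positive radial decaying solution of $\Delta Q-Q+Q^p=0$. Solutions with $\|u_0\|_2<\|Q\|_2$ are global \cite{W1}. Slightly above this mass there is a stable kind of collapse, which obeys the \emph{log-log law}
\begin{equation}\label{loglog}
 \frac{\|\nabla u(t)\|_2}{\|\nabla Q\|_2}\sim
 \Big(\frac{\log|\log(T-t)|}{2\pi(T-t)}\Big)^{1/2}\qquad\text{as }t\uparrow T .
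\end{equation}
This law was predicted in \cite{LPSS}, first obtained rigorously by Perelman \cite{Pe}, and analyzed in the energy space by Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,MR5,Ra}. For a small universal $\alpha^*>0$ let
\[
 \cO=\{u_0\in H^1:\ \|Q\|_2<\|u_0\|_2<\|Q\|_2+\alpha^*,\ \text{\eqref{loglog} holds for some }T\in(0,\infty)\}.
\]
They proved that $\cO$ is open and contains all data of negative energy in this range of masses. Moreover, for $u_0\in\cO$ one has $|u(t)|^2\rightharpoonup\|Q\|_2^2\delta_X+|u^*|^2$ as $t\uparrow T$, with a \emph{blow-up point} $X\in\R^d$ and an \emph{asymptotic profile} $u^*\in L^2$. The regime has since been extended to domains \cite{PR}, to rough data \cite{CR,FM,MMSZ}, and to several points \cite{Fan}. For a log-log bound on the rate at large mass see \cite{KK}.

In this paper we ask how $T=T(u_0)$ and $X=X(u_0)$ depend on $u_0$. The estimates which show that $\cO$ is open also give continuity. Continuity, combined with topological arguments, is what is used in \cite{PR,Fan} to place the singularities. As far as we know, it has remained open whether $T$ and $X$ are differentiable, or even H\"older continuous, and this also for smooth data. The dependence of the blow-up time on parameters was studied numerically in \cite{BCMS}. For the semilinear heat equation, a Lipschitz bound with a logarithmic correction was proved in \cite{GRZ}.

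The difficulty is that the monotonicity formulas of Merle and Rapha\"el control each solution separately. For the difference of two solutions, iterating the local theory loses a factor $(T-t)^{-C\log|\log(T-t)|}$, which is worse than any power. Our main result settles the question for $T$ in the energy space. We write $(f,g)=\operatorname{Re}\int f\bar g$.

\begin{thm}[Differentiability]\label{thm:C1}
The map $T:\cO\to\R$ is continuously Fr\'echet differentiable. More precisely, there is a continuous map $\cO\ni u_0\mapsto Z_0\in H^1$ such that
\[
 dT(u_0)h=(iZ_0,h)\quad\text{for all }h\in H^1,\qquad dE(u_0)Z_0=1 .
\]
\end{thm}

For more regular data we obtain derivatives of any order, also for the blow-up point.

\begin{thm}[Higher regularity]\label{thm:Ck}
Let $k\ge0$. On the open subset $\cO\cap H^{2k+3}$ of $H^{2k+3}$, the maps $T$ and $X$ are of class $C^k$, and their $k$-th derivatives are locally Lipschitz.
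\end{thm}

\begin{remarks}
(i) Since $Z_0\ne0$, the data in $\cO$ with a given blow-up time form a $C^1$ hypersurface.

(ii) Along any smooth family of Schwartz data in $\cO$, for instance when the amplitude of a beam is varied, $T$ and $X$ are $C^\infty$ functions of the parameters.

(iii) No symmetry or decay of the data is assumed. We do not claim that the exponent $2k+3$ is optimal, and we do not know whether $X$ is Lipschitz on $H^1$.

(iv) From the log-log theory we use only Proposition \ref{prop:MR} below. That theory rests on a spectral property, proved for $d=1$ in \cite{MR1} and, with numerical assistance, for $d=2$ in \cite{FMR}. We make no further spectral assumption.
\end{remarks}

The identity $dE(u_0)Z_0=1$ says that blow-up time and energy are canonically conjugate. Our last result shows that the energy can indeed be changed without changing the singularity.

\begin{thm}\label{thm:energy}
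Let $u_0\in\cO$, $T=T(u_0)$ and $\beta\in\R$. Up to restriction, there is exactly one $H^1$ solution $v$ on a left neighborhood of $T$ such that $E(v)=E(u)+\beta$ and
\begin{equation}\label{close}
 \|v(t)-u(t)\|_{H^1}=O\big((T-t)^\kappa\big)\qquad\text{for some }\kappa>0 .
\end{equation}
It satisfies \eqref{close} for every $\kappa<1/2$.
\end{thm}

In particular, $T$, $X$ and $u^*$ do not determine a log-log solution, nor even the sign of its energy.

\begin{remark}
The idea behind Theorem \ref{thm:C1} is as follows. Let $T_\nu$ be the time at which the solution reaches the scale $\nu$. Its symplectic gradient solves the linearized equation backwards from $T_\nu$, where it has size about $\nu^2$. The backward flow amplifies one mode by about $\nu^{-2}$, and everything else by at most about $\nu^{-1}$. The exceptional mode is measured by the linearized energy, which is \emph{exactly} conserved and has the same value for all $\nu$. So it drops out of the difference of two gradients, and the gradients converge.

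Our tools have well-known origins. We use Weinstein's coercivity estimate \cite{W2}, a variant of the mixed energy--Morawetz functional of Rapha\"el and Szeftel \cite{RS}, the Lyapunov--Perron method, and integration backwards from the singularity as in Bourgain and Wang \cite{BW}.
\end{remark}

Section \ref{sec:basic} contains the notation and describes the linearized flow over one unit of rescaled time, see Proposition \ref{prop:step}. In Section \ref{sec:back} we iterate this backwards and prove Theorem \ref{thm:C1}. In Section \ref{sec:forward} we iterate it forwards and prove Theorem \ref{thm:Ck}. Theorem \ref{thm:energy} is proved in Section \ref{sec:energy}.

\section{Basic estimates}\label{sec:basic}

All spaces are regarded as real. We write $z=z_1+iz_2$ for the real and imaginary parts of a function, and
\[
 \Lambda=\tfrac d2+y\cdot\nabla,\qquad L_+=-\Delta+1-pQ^{p-1},\qquad L_-=-\Delta+1-Q^{p-1}.
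\]
Since $N$ is a polynomial in $u,\bar u$, the flow $S_t$ of \eqref{nls} depends smoothly on the data in each $H^m$, $m\ge1$, and regularity persists up to the blow-up time. See \cite{Caz} for the local theory. The derivative of the flow solves the case $f=0$ of
\begin{equation}\label{lin}
 iw_t+\Delta w+N'(u)w=f .
\end{equation}
If $w,\tilde w$ are $H^1$ solutions with $f=0$, then
\begin{equation}\label{cons}
 (iw,\tilde w)\qquad\text{and}\qquad e(w):=dE(u)w=(iu_t,w)
\end{equation}
are constant in time. The first is constant because $N'(u)$ is symmetric, the second by conservation of energy.

The operator $L_+$ is invertible on radial Schwartz functions, and from radial $H^2$ to radial $L^2$. Solving order by order, we find real radial Schwartz functions $P_j$ such that $P=P_b=Q+\sum_{j=1}^{60}b^{2j}P_j$ satisfies
\begin{equation}\label{P}
 \Delta P-P+\tfrac{b^2}4|y|^2P+P^p=O(b^{122}).
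\end{equation}
The error is a polynomial in $b^2$ with Schwartz coefficients. Then $Q_b:=e^{-ib|y|^2/4}P_b$ solves $\Delta Q_b-Q_b+ib\Lambda Q_b+N(Q_b)=O(b^{122})$.

\begin{prop}[Merle--Rapha\"el]\label{prop:MR}
Let $\varphi\in\cO$ and $b_*>0$. There are a time $t_0\geq 0$ and a neighborhood $\cU\subset\cO$ of $\varphi$ with the following property. For $u_0\in\cU$ one has $T(u_0)>t_0$, and on $[t_0,T(u_0))$
\begin{equation}\label{decomp}
 u(t,x)=\frac{e^{i\gamma(t)}}{\lambda(t)^{d/2}}\,\big(Q_{b(t)}+\veps(t)\big)\Big(\frac{x-x(t)}{\lambda(t)}\Big).
\end{equation}
The parameters are $C^1$ in $t$, and $b(t_0),\lambda(t_0)$ are continuous in $u_0$. Moreover $0<b\le b_*$, $\|\veps\|_2\le1$, $x(t)\to X(u_0)$, and with $ds=\lambda^{-2}dt$,
\begin{equation}\label{small}
 \|\nabla\veps\|_2+|b_s|+\Big|\frac{\lambda_s}\lambda+b\Big|+\frac{|x_s|}\lambda+|\gamma_s-1|\le b^{100}.
\end{equation}
\end{prop}

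This is a weak form of the description of the log-log regime in \cite{MR4,Ra}. For its formulation as a bootstrap on an open set of data see \cite{PR,CR}, and for a review see \cite{Fan}.

In those papers the right side of \eqref{small} is $e^{-c/b}$, and $P_b$ is replaced by a real radial profile $\tilde P_b$. That profile solves \eqref{P} with an error $O(e^{-c/b})$ in $L^2$, and $e^{c|y|}(\tilde P_b-Q)\to0$ uniformly as $b\to0$ \cite[Proposition 1]{MR4}. The change of profile is harmless. Indeed, $r=\tilde P_b-P_b$ satisfies
\[
 L_+r=\tfrac{b^2}4|y|^2r+o(1)r+O(b^{122}).
\]
Splitting at $|y|=b^{-1/2}$ gives $b^2\||y|^2r\|_2\le b\|r\|_2+O(b^{122})$. Hence $\|r\|_{H^2}+b\|yr\|_2=O(b^{122})$, and the difference of the profiles can be absorbed in $\veps$.

\smallskip
We use the following conventions. We fix $\delta\in(0,1/100]$ and then take $b_*$ small, depending on $\delta$. Our statements are local and are transported by the flow, so we may assume $t_0=0$ and $s(0)=0$. We shrink $\cU$ so that $b(0)$ and $\lambda(0)$ vary by at most a factor two. The constants $c,C$ and those in $O(\cdot)$ depend only on $d$ and $\delta$. The constants $K$ may also depend on $\cU$ and on other fixed parameters, but not on $t$ or on $u_0\in\cU$.

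We have $\lambda\|\nabla u\|_2=\|\nabla Q\|_2+O(b)$, so $\lambda$ decreases to $0$ and $s\to\infty$ as $t\uparrow T$. By \eqref{small}, the function $b^{-100}\lambda^\delta$ decreases. Also $ds\le2|d\lambda|/(b\lambda)$, $|(\lambda^2)_t|\le1$ and $|x_s|\le|\lambda_s|$. Therefore
\begin{gather}
 b^{-100}\le K\lambda^{-\delta},\qquad \int_s^\infty\lambda^\mu\,ds'\le K\lambda(s)^{\mu-\delta}\quad(\mu\ge\tfrac12),\label{clock}\\
 \lambda^2\le T-t\le K\lambda,\qquad |X-x(t)|\le\lambda .\label{rest}
\end{gather}
Let $t_n$ be the time at which $s=n$. An index $n$ denotes evaluation at $t_n$. Thus
\begin{equation}\label{ratio}
 \lambda_{n+1}/\lambda_n=1-b_n+O(b_n^2).
\end{equation}

The \emph{renormalization} of a function $w$ at time $t$ is $W(y)=\lambda^{d/2}e^{-i\gamma}w(x(t)+\lambda y)$. We put $\|w\|_t=\|W\|_{H^1}$. We write $|f|_t$ for the $W^{1,q'}$ norm of the renormalization of $\lambda^2f$.

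Since $\frac1{q'}=\frac12+\frac{p-1}{2q}$ and $H^1\subset L^{2q}$, H\"older's inequality gives
\begin{equation}\label{multi}
 \|f_1\cdots f_p\|_{W^{1,q'}}\le C\big(\|\nabla f_1\|_2+\|f_1\|_{2q}\big)\prod_{j\ge2}\|f_j\|_{H^1}.
\end{equation}
In particular $|f_1\cdots f_p|_t\le C\prod_j\|f_j\|_t$. We apply this and the Strichartz estimate with forcing in $L^{q'}_tW^{1,q'}_x$ on a bounded number of short intervals. For solutions of \eqref{lin} we obtain
\begin{equation}\label{local}
 \|w(t)\|_t\le C\big(\|w(t')\|_{t'}+F_n\big)\quad\text{for }t,t'\in[t_n,t_{n+1}],\qquad F_n:=\sup_{[t_n,t_{n+1}]}|f|_t .
\end{equation}
By the Gagliardo--Nirenberg inequality, $\|\veps\|_{2q}\le C\|\nabla\veps\|_2^{5/12}\le Cb^{40}$. Hence the renormalization of $\lambda^2u_t$ is
\begin{equation}\label{ut}
 i\Delta(Q_b+\veps)+iN(Q_b+\veps)=iQ_b+b\Lambda Q_b+O(b^{40})\qquad\text{in }H^{-1}.
\end{equation}

If we drop $\veps$ and freeze $b$, the homogeneous equation \eqref{lin} becomes
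\begin{equation}\label{frozen}
 iW_s+\Delta W-W+ib\Lambda W+N'(Q_b)W=0 .
\end{equation}
We first follow $2d+4$ modes of this equation. Let $\omega=e^{ib|y|^2/4}W$ and $\rho=4\,\partial P/\partial(b^2)$, and put
\begin{gather*}
 m=(\omega_1,P),\qquad I=(\omega_1,|y|^2P),\qquad \xi=(\omega_1,yP),\\
 g=(\omega_2,\rho),\qquad \pi=(\omega_2,\Lambda P),\qquad \eta=(\omega_2,\nabla P),\\
 a_0^\pm=b^2I-2m\mp2b\pi,\qquad a_j^\pm=b\xi_j\mp2\eta_j\quad(1\le j\le d).
\end{gather*}
At $b=0$ the function $\rho=\rho_0$ solves $L_+\rho_0=|y|^2Q$. Since $L_+\Lambda Q=-2Q$, we get $(\rho_0,Q)=\frac12\|yQ\|_2^2\neq0$, while $(\Lambda Q,Q)=0$. So the functionals $m,I,\xi,g,\pi,\eta$ are linearly independent, uniformly for small $b$.

By \eqref{ut}, for every $w\in H^1$,
\begin{equation}\label{ea}
 \lambda^2e(w)=(-Q_b+ib\Lambda Q_b,W)+O(b^{40})\|w\|_t=\tfrac12a_0^-+O(b^{40})\|w\|_t .
\end{equation}

\begin{lem}\label{lem:modes}
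Let $r_0=2$ and $r_j=1$ for $1\le j\le d$. Along \eqref{frozen}, up to errors $O(b^{120})\|W\|_2$,
\[
 m'=0,\qquad g'=-I,\qquad (a_j^\pm)'=\pm r_jb\,a_j^\pm .
\]
\end{lem}

\begin{proof}
Let $L_\pm^b$ be obtained from $L_\pm$ by replacing $Q$ with $P$ and subtracting $\frac{b^2}4|y|^2$. Then \eqref{frozen} reads $\partial_s\omega_1=L_-^b\omega_2$, $\partial_s\omega_2=-L_+^b\omega_1$. We use \eqref{P} and its derivatives with respect to translation, dilation and $b^2$. Up to Schwartz errors $O(b^{120})$, they give
\begin{gather*}
 L_-^bP=0,\qquad L_-^b(yP)=-2\nabla P,\qquad L_-^b(|y|^2P)=-4\Lambda P,\\
 L_+^b\nabla P=\tfrac{b^2}2yP,\qquad L_+^b\Lambda P=-2P+b^2|y|^2P,\qquad L_+^b\rho=|y|^2P .
\end{gather*}
Up to the stated errors, $m'=0$, $\xi'=-2\eta$, $I'=-4\pi$, $\eta'=-\frac{b^2}2\xi$, $\pi'=2m-b^2I$ and $g'=-I$. The claim follows.
\end{proof}

The rest of $W$ is measured by an energy. Fix a smooth, non-increasing, compactly supported $\chi$ on $[0,\infty)$ with $\chi=1$ on $[0,1]$ and $r|\chi'(r)|\le\delta$. Let $R=b^{-1/4}$, and define $\phi$ by $\phi(0)=0$ and $\nabla\phi=\frac12\chi(|y|/R)y$. Put
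\[
 z=e^{ib\phi}W,\qquad Lz=L_+z_1+iL_-z_2,\qquad H=(Lz,z),\qquad \Gamma=m^2+|\xi|^2+I^2+g^2 .
\]
The $H^1$ norms of $z$ and $W$ are comparable, and $z=\omega$ for $|y|\le R$.

\begin{lem}\label{lem:energy}
One has $H\ge c\|W\|_{H^1}^2-C\Gamma$. Along \eqref{frozen},
\begin{equation}\label{Hprime}
 -2(1+\delta)b\,(H+C\Gamma)-Cb^{3/2}\|W\|_{H^1}^2\le H'\le Cb^{3/2}\|W\|_{H^1}^2 .
\end{equation}
\end{lem}

\begin{proof}
Weinstein's estimate \cite{W2}, see also \cite{RS}, states that
\[
 (Lz,z)\ge c\|z\|_{H^1}^2-C\big[(z_1,Q)^2+|(z_1,yQ)|^2+(z_1,|y|^2Q)^2+(z_2,\rho_0)^2\big].
\]
The bracket is at most $C\Gamma+Cb^4\|W\|_2^2$, which proves the first claim.

Choose smooth cutoffs with $\theta_1^2+\theta_2^2=1$, $|\nabla\theta_i|\le C/R$, $\theta_1=1$ on $|y|\le R/2$ and $\theta_1=0$ on $|y|\ge R$. Then
\[
 H=\sum_i(L\theta_iz,\theta_iz)+O(R^{-2})\|z\|_2^2 .
\]
We apply Weinstein's estimate to $\theta_1z$, whose bracket obeys the same bound as before. On the support of $\theta_2$ we have $pQ^{p-1}\le1$. Hence
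\begin{equation}\label{outer}
 \int_{|y|\ge R}|\nabla z|^2\le H+C\Gamma+Cb^{1/2}\|z\|_{H^1}^2 .
\end{equation}

By density we may compute $H'$ for Schwartz data. Let $A=(1-\chi(|y|/R))y$ and $B=A\cdot\nabla+\frac12\operatorname{div}A$. Equation \eqref{frozen} becomes
\[
 z_s=-iLz-bBz+iVz,\qquad V=b^2\big(y\cdot\nabla\phi-|\nabla\phi|^2\big)+N'(e^{ib\phi}Q_b)-N'(Q).
\]
The coefficients of $V$ are $O(b^2R^2)=O(b^{3/2})$ in $W^{1,\infty}$. So $H'=-2b(Lz,Bz)+O(b^{3/2})\|z\|_{H^1}^2$. We have $(z,Bz)=0$ and
\[
 (-\Delta z,Bz)=\int DA\,\nabla z\cdot\nabla\bar z-\frac14\int(\Delta\operatorname{div}A)|z|^2 .
\]
The last term is $O(R^{-2})\|z\|_2^2$. The potential terms in $(Lz,Bz)$ are $O(R^{-2})\|z\|_{H^1}^2$, because $A=0$ for $|y|\le R$ and $Q$ decays exponentially. Thus
\[
 H'=-2b\int DA\,\nabla z\cdot\nabla\bar z+O(b^{3/2})\|z\|_{H^1}^2 .
\]
The symmetric matrix $DA$ vanishes for $|y|\le R$ and satisfies $0\le DA\le1+\delta$. Now \eqref{outer} gives \eqref{Hprime}.
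\end{proof}

With $H_+=\max(H,0)$ we define
\[
 \cC=H_++b^{-1}g^2+b^{-8}m^2,\qquad \cA_j^\pm=b^{-8}(a_j^\pm)^2,\qquad
 \Sigma=\cC+\sum_{j=0}^d(\cA_j^++\cA_j^-).
\]
Since $2b\xi_j=a_j^++a_j^-$ and $2b^2I=a_0^++a_0^-+4m$, we have
\begin{equation}\label{equiv}
 I^2\le Cb^4\Sigma,\qquad\Gamma\le Cb\,\Sigma,\qquad c\|W\|_{H^1}^2\le\Sigma\le Cb^{-8}\|W\|_{H^1}^2 .
\end{equation}

\begin{prop}[One step]\label{prop:step}
Let $w$ solve \eqref{lin}, and evaluate the above quantities on its renormalization $W_n$ at time $t_n$, with $b=b_n$. Put $\cE_n=Cb_n^{3/2}\Sigma_n+Cb_n^{-18}F_n^2$. Then
\begin{gather}
 \big(1-2(1+\delta)b_n\big)\cC_n-\cE_n\le\cC_{n+1}\le\cC_n+\cE_n,\label{stepC}\\
 \big|\cA^\pm_{j,n+1}-(1\pm2r_jb_n)\cA^\pm_{j,n}\big|\le\cE_n .\label{stepA}
\end{gather}
\end{prop}

\begin{proof}
Write $b=b_n$, and let $\widehat W$ solve \eqref{frozen} with $\widehat W(0)=W_n$. By Lemmas \ref{lem:modes} and \ref{lem:energy} and by \eqref{equiv}, along $\widehat W$ we have $|(b^{-1}g^2)'|\le Cb^{3/2}\Sigma$ and, almost everywhere,
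\[
 -2(1+\delta)b\,\cC-Cb^{3/2}\Sigma\le\cC'\le Cb^{3/2}\Sigma,\qquad
 (\cA_j^\pm)'=\pm2r_jb\,\cA_j^\pm+O(b^{3/2})\Sigma .
\]
Each of these quantities changes by $O(b)\Sigma_n$ in bounded time. Integrating, we get \eqref{stepC} and \eqref{stepA} with $\widehat W(\hat s)$ and $b$ in place of $W_{n+1}$ and $b_{n+1}$, whenever $\hat s=1+O(b^{100})$.

It remains to compare the two flows. By the symmetries of \eqref{nls} we may assume $t_n=0$ and $(\lambda,x,\gamma)(t_n)=(1,0,0)$. Let
\[
 U(t,x)=\hat\lambda^{-d/2}e^{i\hat s}Q_b(x/\hat\lambda),\qquad\hat\lambda^2=1-2bt,\qquad \hat s=\int_0^t\hat\lambda^{-2}.
\]
In the variables attached to $U$, equation \eqref{frozen} is \eqref{lin} with $U$ in place of $u$ and $f=0$. By \eqref{small}, the parameters of $u$ and $U$ differ by $O(b^{100})$ up to time $t_{n+1}$. Hence $\|\nabla(u-U)\|_2+\|u-U\|_{2q}\le Cb^{40}$. Now \eqref{multi} and \eqref{local} give
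\[
 W_{n+1}=\mathcal G\,\widehat W(\hat s)+Y,\qquad\|Y\|_{H^1}\le Cb^{40}\|W_n\|_{H^1}+CF_n .
\]
Here $\hat s=1+O(b^{100})$, and $\mathcal G$ is a dilation, translation and phase rotation whose parameters are within $O(b^{100})$ of the identity.

Our linear functionals are pairings with Schwartz functions that depend smoothly on $b$, and
\[
 H=\int\big(|\nabla W+ibW\nabla\phi|^2+|W|^2\big)-\big(N'(e^{-ib\phi}Q)W,W\big).
\]
A change of variables therefore shows that applying $\mathcal G$ and replacing $b$ by $b_{n+1}$ alters $\cC$ and $\cA_j^\pm$ by $O(b^{90})\|W_n\|_{H^1}^2$. Adding $Y$ alters them by at most
\[
 Cb^{-8}\big(\|W_n\|_{H^1}\|Y\|_{H^1}+\|Y\|_{H^1}^2\big)\le b^{3/2}\Sigma_n+Cb^{-18}\|Y\|_{H^1}^2 .
\]
Both errors are bounded by $\cE_n$.
\end{proof}

\section{Backward bound and differentiability}\label{sec:back}

The a priori estimate behind Theorem \ref{thm:C1} is the following.

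\begin{prop}[Backward bound]\label{prop:back}
Let $w$ solve \eqref{lin} with $f=0$, and let $0\le t\le t'<T$. Then
\begin{equation}\label{back}
 \|w(t)\|_t\le K\lambda(t')^{-\delta}\Big(\frac{\lambda(t)}{\lambda(t')}\Big)^{\mu}\|w(t')\|_{t'}
\end{equation}
with $\mu=2+\delta$. If $e(w)=0$, then \eqref{back} holds with $\mu=1+2\delta$.
\end{prop}

\begin{proof}
Summing the lower bounds in Proposition \ref{prop:step} gives $\Sigma_{n+1}\ge(1-4b_n-Cb_n^{3/2})\Sigma_n$. If $e(w)=0$, then $\cA_{0,n}^-\le Cb_n^{72}\Sigma_n$ by \eqref{ea}, and the same sum gives
\begin{equation}\label{improved}
 \Sigma_{n+1}\ge\big(1-2(1+\delta)b_n-Cb_n^{3/2}\big)\Sigma_n .
\end{equation}
By \eqref{ratio}, the sequence $\lambda_n^{-2\mu}\Sigma_n$ is non-decreasing in both cases. The claim follows from \eqref{equiv}, \eqref{clock} and \eqref{local}.
\end{proof}

Next we need a differentiable version of the time at which $u$ reaches a given scale.

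\begin{lem}\label{lem:hit}
For small $\nu>0$ there is a $C^1$ function $T_\nu$ on $\cU$ with $\lambda(T_\nu)=\nu(1+O(b_*))$ and
\[
 dT_\nu(u_0)h=(iZ_\nu(0),h).
\]
Here $Z_\nu$ solves \eqref{lin} with $f=0$, the map $u_0\mapsto Z_\nu(0)\in H^1$ is continuous, and
\begin{equation}\label{Znu}
 e(Z_\nu)=1,\qquad\|Z_\nu(T_\nu)\|_{T_\nu}\le K\nu^{2-\delta}.
\end{equation}
\end{lem}

We first show how this gives the main result.

\begin{thm}[Theorem \ref{thm:C1}, with decay]\label{thm:Z}
$T$ is $C^1$ on $\cU$, and $dT(u_0)h=(iZ(0),h)$ for a solution $Z$ of \eqref{lin} with $f=0$. The map $u_0\mapsto Z(0)\in H^1$ is continuous, and
\begin{equation}\label{Zdecay}
 e(Z)=1,\qquad\|Z(t)\|_t\le K\lambda(t)^{2-3\delta}.
\end{equation}
\end{thm}

\begin{proof}
We let $\nu$ run through the small powers of two. Note that $T_\nu<T_{\nu/2}$. By \eqref{Znu} and the first part of Proposition \ref{prop:back}, both $Z_\nu$ and $Z_{\nu/2}$ have norm at most $K\nu^{2-2\delta}$ at time $T_\nu$. Since $e(Z_{\nu/2}-Z_\nu)=0$, the second part gives
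\begin{equation}\label{telescope}
 \|Z_{\nu/2}(t)-Z_\nu(t)\|_t\le K\lambda(t)^{1+2\delta}\,\nu^{1-5\delta}\qquad(0\le t\le T_\nu).
\end{equation}
Thus $Z_\nu(0)$ converges in $H^1$, uniformly on $\cU$, to a limit $Z(0)$. This limit is continuous in $u_0$, and $e(Z)=1$. By \eqref{rest}, $T_\nu\to T$. So $T$ is $C^1$ with the stated derivative.

For $t\in[T_{2\nu},T_\nu]$ we have $\|Z_\nu(t)\|_t\le K\nu^{2-2\delta}$ by \eqref{back}. Adding \eqref{telescope} for $\nu,\nu/2,\dots$ gives \eqref{Zdecay} for $t$ near $T$. For the remaining times it follows from \eqref{back}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hit}]
We measure the mass at frequencies above $1/\nu$. Let
\[
 M_\nu=-\nu^2\Delta(1-\nu^2\Delta)^{-1},\qquad J(t,u_0)=(M_\nu u(t),u(t)),\qquad G(r)=(M_rQ,Q).
\]
Then $G'>0$ and $2(M_rQ,\Lambda Q)=rG'(r)$. The function $J$ is $C^1$, because $u\in C_tH^1\cap C^1_tH^{-1}$ and $M_\nu$ is bounded on $H^1$.

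Consider the interval of times on which $r=\nu/\lambda(t)$ lies in $[1/2,2]$. There $\|M_r\veps\|_{H^1}\le C\|\nabla\veps\|_2$. Using \eqref{ut} and $(M_rQ_b,iQ_b)=0$, we obtain $J=G(r)+O(b)$ and
\[
 \lambda^2\partial_tJ=2b\,(M_rQ_b,\Lambda Q_b)+O(b^{40})=b\,rG'(r)+O(b^2)\ge cb .
\]
Hence this interval contains exactly one time $T_\nu$ with $J=G(1)$, and at that time $r=1+O(b_*)$.

The implicit function theorem gives a $C^1$ branch of solutions of $J=G(1)$ through $(T_\nu,u_0)$. Locally it stays in the intervals just described, since $\lambda\|\nabla u\|_2=\|\nabla Q\|_2+O(b_*)$ and $\|\nabla u(t)\|_2$ is continuous in $(t,u_0)$. So $T_\nu$ is $C^1$.

Let $Z_\nu$ be the solution of \eqref{lin} with $f=0$ and
\[
 iZ_\nu=-\frac{M_\nu u}{(M_\nu u,u_t)}\qquad\text{at }t=T_\nu .
\]
It depends continuously on $u_0$. If $w$ is the homogeneous solution with $w(0)=h$, then by \eqref{cons}
\[
 dT_\nu(u_0)h=(iZ_\nu,w)(T_\nu)=(iZ_\nu(0),h).
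\]
Moreover $e(Z_\nu)=-(u_t,iZ_\nu)=1$. Finally $\|Z_\nu(T_\nu)\|_{T_\nu}\le C\nu^2/b\le K\nu^{2-\delta}$.
\end{proof}

\section{Forward bound and higher regularity}\label{sec:forward}

Forward in time, only the $d+1$ modes $a_j^+$ grow at a definite rate. They correspond to moving $T$ and $X$. By the uniform independence of our functionals, there are $\psi_0,\dots,\psi_d\in H^1$ whose renormalizations at time $0$ satisfy
\[
 m=g=a_0^-=\dots=a_d^-=0,\qquad a_i^+(\psi_j)=\delta_{ij},
\]
and have $H^1$ norm at most $Cb_0^{-2}$. For $\mathbf c\in\R^{d+1}$ we write $\mathbf c\cdot\psi=\sum_j\mathbf c_j\psi_j$.

\begin{prop}[Forward bound]\label{prop:forward}
\textup{(i)} Every solution of \eqref{lin} on $[0,t']$, $t'<T$, satisfies
\[
 \sup_{t\le t'}\lambda^3\|w\|_t\le K\Big(\|w(0)\|_{H^1}+\sup_{t\le t'}\lambda^{3-\delta}|f|_t\Big).
\]
\textup{(ii)} Let $0\le\mu\le1/2$. There is a linear map $(h,f)\mapsto\mathbf c\in\R^{d+1}$ such that the solution of \eqref{lin} with $w(0)=h-\mathbf c\cdot\psi$ satisfies
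\begin{equation}\label{slow}
 |\mathbf c|+\sup_{t<T}\lambda^{\mu+\delta}\|w\|_t\le KD,\qquad D:=\|h\|_{H^1}+\sup_{t<T}\lambda^\mu|f|_t .
\end{equation}
\end{prop}

\begin{proof}
We use repeatedly that $x_{n+1}\le(1-\delta b_n)x_n+b_nY$ for all $n$ implies $x_n\le\max(x_0,Y/\delta)$.

(i) Extend $f$ by zero beyond $t'$. Proposition \ref{prop:step} gives $\Sigma_{n+1}\le(1+5b_n)\Sigma_n+Cb_n^{-18}F_n^2$. Apply the above to $x_n=\lambda_n^6\Sigma_n$, using \eqref{clock} and \eqref{ratio}. Then use \eqref{equiv} and \eqref{local}.

(ii) Let $\cA^+=\sum_j\cA_j^+$ and $\cB=\Sigma-\cA^+$. Fix $\bar n$, and suppose that $\mathbf c$ is such that $\cA^+_{\bar n}=0$. Put
\[
 x_n=\lambda_n^{2(\mu+\delta)}\cA_n^+,\qquad y_n=\lambda_n^{2(\mu+\delta)}\cB_n,\qquad S=\max_{n\le\bar n}(x_n+y_n).
\]
Proposition \ref{prop:step} gives $\cA^+_{n+1}\ge(1+2b_n)\cA_n^+-C\cE_n$ and $\cB_{n+1}\le\cB_n+C\cE_n$. With $Y=Cb_*^{1/2}S+KD^2$, we obtain for $n<\bar n$
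\[
 x_n\le(1-\delta b_n)x_{n+1}+b_nY,\qquad y_{n+1}\le(1-\delta b_n)y_n+b_nY .
\]
Since $x_{\bar n}=0$, it follows that $x_n\le Y/\delta$ and $y_n\le y_0+Y/\delta$. By the choice of $\psi$,
\[
 |\mathbf c|^2\le2b_0^8\cA_0^++KD^2,\qquad \cB_0\le Cb_0^{-4}|\mathbf c|^2+KD^2 .
\]
Hence $y_0\le Cx_0+KD^2$, and so $S\le Cb_*^{1/2}S+KD^2$. As $b_*$ is small, \eqref{slow} holds on $[0,t_{\bar n}]$, with $K$ independent of $\bar n$.

The condition $\cA^+_{\bar n}=0$ is a system of $d+1$ linear equations for $\mathbf c$. The case $D=0$ of our estimate shows that it is uniquely solvable. Its solution is linear in $(h,f)$ and bounded uniformly in $\bar n$. We obtain the required map by letting $\bar n\to\infty$ along a fixed ultrafilter.
\end{proof}

Now fix $k$, put $\ell=8(k+1)$ and take $\delta\le1/(100\ell)$. The next lemma describes, to high order, the data that have the same blow-up time and point as $u_0$. We write $\Theta=(T,X)$.

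\begin{lem}\label{lem:jet}
For every $u_0\in\cU$ there is a polynomial map $\Pi_{u_0}:H^1\to\R^{d+1}$ of degree at most $\ell$ with the following properties. Its coefficients are bounded by $K$, it vanishes at $0$, and its linear part is the map $h\mapsto\mathbf c(h,0)$ of Proposition \ref{prop:forward}\textup{(ii)} with $\mu=0$. If $\|h\|_{H^1}\le1/K$, $u_0+h\in\cU$ and $\Pi_{u_0}(h)=0$, then
\[
 |\Theta(u_0+h)-\Theta(u_0)|\le K\|h\|_{H^1}^{k+1}.
\]
\end{lem}

\begin{proof}
Let $\sigma=\|h\|_{H^1}>0$. Apply Proposition \ref{prop:forward}(ii) to $(h,0)$ to obtain $\mathbf c^{(1)}$ and $w_1$. For $2\le j\le\ell$, let $-f_j$ be the part of $N(u+w_1+\dots+w_{j-1})$ which is homogeneous of degree $j$ in $h$. Apply the proposition to $(0,f_j)$, with $\mu=(2j-2)\delta$, to obtain $\mathbf c^{(j)}$ and $w_j$. Each term of $f_j$ contains at least two factors $w_i$. So \eqref{multi} and induction give
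\[
 |f_j|_t\le K\sigma^j\lambda^{-(2j-2)\delta},\qquad |\mathbf c^{(j)}|\le K\sigma^j,\qquad\|w_j\|_t\le K\sigma^j\lambda^{-(2j-1)\delta}.
\]
We set $\Pi_{u_0}=\sum_j\mathbf c^{(j)}$.

Suppose that $\Pi_{u_0}(h)=0$. Then $\tilde u=u+\sum_jw_j$ has initial value $u_0+h$. Let $t'$ be the time at which $\lambda=\sigma^{\ell/8}=\sigma^{k+1}$. On $[0,t']$ we have $\lambda^{-2\delta}\le\sigma^{-1/8}$. Hence $\|\tilde u-u\|_t\le K\sigma^{1/2}$, and $\tilde u$ solves \eqref{nls} up to an error of size $K\sigma^{(\ell+1)/2}$ in the norm $|\cdot|_t$.

Let $v$ be the exact solution with data $u_0+h$, and let $\zeta=v-\tilde u$. As long as $t\le t'$ and $\|\zeta\|_t\le\sigma^{1/4}$, the function $\zeta$ solves \eqref{lin} with zero data and
\[
 |f|_t\le K\sigma^{(\ell+1)/2}+K\sigma^{1/4}\|\zeta\|_t .
\]
Proposition \ref{prop:forward}(i) gives
\[
 \sup\lambda^3\|\zeta\|_t\le K\sigma^{(\ell+1)/2}+K\sigma^{1/8}\sup\lambda^3\|\zeta\|_t .
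\]
For small $\sigma$ this yields $\|\zeta\|_t\le K\sigma^{(\ell+1)/2-3\ell/8}\le K\sigma^{1/2}$. By continuity, $v$ exists on $[0,t']$ and $\|v(t')-u(t')\|_{t'}\le K\sigma^{1/2}$.

The solution $v$ has its own decomposition \eqref{decomp}. Comparing gradients, we see that its scale at time $t'$ is within a factor two of $\lambda(t')$. Both remainders $\veps$ are small in $L^{2q}$. So its center is within $C\lambda(t')$ of $x(t')$, since otherwise the renormalization of $v-u$ would not be small in $L^{2q}$. Applying \eqref{rest} to both solutions gives $|\Theta(u_0+h)-\Theta(u_0)|\le K\lambda(t')$.
\end{proof}

Translations in time and space are transversal to the zero set of $\Pi_{u_0}$.

\begin{lem}\label{lem:transversal}
Let $u_0\in\cU$ lie in a bounded subset of $H^3$. Then for all $(\tau,x_0)\in\R^{1+d}$,
\[
 \big|d\Pi_{u_0}(0)\big(\tau u_t(0)+x_0\cdot\nabla u_0\big)\big|\ge K^{-1}|(\tau,x_0)| .
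\]
\end{lem}

\begin{proof}
The function $w=\tau u_t+x_0\cdot\nabla u$ is an $H^1$ solution of \eqref{lin} with $f=0$. Let $\mathbf c=d\Pi_{u_0}(0)w(0)$, and split $w(0)$ into $w(0)-\mathbf c\cdot\psi$ and $\mathbf c\cdot\psi$. Proposition \ref{prop:forward} gives
\[
 \|w\|_t\le K\lambda^{-\delta}|(\tau,x_0)|+K\lambda^{-3}|\mathbf c| .
\]
By \eqref{ut}, the renormalization of $w$ equals $\lambda^{-2}\tau(iQ+O(b))+\lambda^{-1}x_0\cdot(\nabla Q+O(b))$ in $H^{-1}$. Hence $\|w\|_t\ge c\lambda^{-1}|(\tau,x_0)|$ when $\lambda\le1$. We conclude by choosing $t$ so that $\lambda(t)$ equals a sufficiently small constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Ck}]
Let $\varphi\in\cO\cap H^{2k+3}$, and let $\|\cdot\|$ denote the norm of $H^{2k+3}$. By \eqref{nls}, each time derivative of the flow costs two space derivatives. So the map
\[
 \Phi(\tau,x_0,v_0)=(S_\tau v_0)(\cdot+x_0)\in H^1
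\]
is $C^{k+1}$ near $(0,0,\varphi)$ in $\R^{1+d}\times H^{2k+3}$. On a small neighborhood it has bounded derivatives and takes values in $\cU$. Clearly $\Theta(\Phi(\tau,x_0,v_0))=\Theta(v_0)-(\tau,x_0)$.

For $u_0$ near $\varphi$ in $H^{2k+3}$, consider the equation
\[
 \Pi_{u_0}\big(\Phi(\tau,x_0,v_0)-u_0\big)=0 .
\]
By Lemma \ref{lem:transversal} and the implicit function theorem, it has a solution $(\tau,x_0)=\Theta_{u_0}(v_0)$ with $\Theta_{u_0}(u_0)=0$. This solution is defined for $\|v_0-u_0\|\le1/K$ and is bounded by $K$ in $C^{k+1}$. Lemma \ref{lem:jet} gives
\[
 |\Theta(v_0)-\Theta(u_0)-\Theta_{u_0}(v_0)|\le K\|v_0-u_0\|^{k+1}.
\]
Expanding $\Theta_{u_0}$, we find a continuous polynomial $\mathsf p_{u_0}$ of degree at most $k$ with
\[
 |\Theta(v_0)-\mathsf p_{u_0}(v_0)|\le K\|v_0-u_0\|^{k+1},
\]
uniformly for $u_0,v_0$ near $\varphi$.

The rest is the classical converse of Taylor's theorem. The polynomial $\mathsf p_{u_0}-\mathsf p_{v_0}$ is bounded by $K\|v_0-u_0\|^{k+1}$ on the ball of radius $\|v_0-u_0\|$ around $v_0$. So its $j$-th derivative at $v_0$ is at most $K\|v_0-u_0\|^{k+1-j}$. Put $\Theta^{(j)}(u_0)=d^j\mathsf p_{u_0}(u_0)$, so that $\Theta^{(0)}=\Theta$. It follows that $\Theta^{(j)}$ has derivative $\Theta^{(j+1)}$ for $j<k$, and that $\Theta^{(k)}$ is Lipschitz.
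\end{proof}

\section{Existence of solutions with the same singularity and arbitrary energy}\label{sec:energy}

We construct $v$ by moving away from $u$ in the direction $Z$ of Theorem \ref{thm:Z}. Let $\mathcal R(w)=N(u+w)-N(u)-N'(u)w$. For $\|w\|_t,\|\tilde w\|_t\le1$, the bound \eqref{multi} and a Taylor expansion give
\begin{gather}
 |\mathcal R(w)-\mathcal R(\tilde w)|_t\le C\big(\|w\|_t+\|\tilde w\|_t\big)\|w-\tilde w\|_t,\label{R}\\
 E(u+w)-E(u)=e(w)+O\big(\lambda^{-2}\|w\|_t^2\big).\label{E}
\end{gather}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
\emph{Existence.} Suppose that $|f|_t\le\lambda^{7/2}$. For each $n$, take the solution of \eqref{lin} with forcing $f\mathbf 1_{[t_n,t_{n+1}]}$ which vanishes after $t_{n+1}$. Let $\mathcal Df$ be the sum of these solutions. By \eqref{local}, \eqref{back} and \eqref{clock},
\begin{equation}\label{duhamel}
 \|\mathcal Df(t)\|_t\le K\lambda(t)^{2+\delta}\sum_{t_{n+1}>t}\lambda_n^{3/2-2\delta}\le K\lambda(t)^{7/2-2\delta}.
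\end{equation}
We look for $v=u+\beta Z+\zeta$ on $[t',T)$, where
\[
 \zeta=-\mathcal D\,\mathcal R(\beta Z+\zeta),\qquad\|\zeta\|_*:=\sup_{t'\le t<T}\lambda^{-3}\|\zeta\|_t\le1 .
\]
By \eqref{Zdecay}, $\|\beta Z+\zeta\|_t\le K\lambda^{2-3\delta}$, where $K$ now depends on $\beta$. By \eqref{R}, the forcing is at most $K\lambda^{4-6\delta}$. For two functions $\zeta,\tilde\zeta$ the forcings differ by at most $K\lambda^{5-3\delta}\|\zeta-\tilde\zeta\|_*$. So \eqref{duhamel} shows that we have a contraction of the unit ball when $t'$ is close to $T$.

The resulting $v$ solves the equation in \eqref{nls}, and by \eqref{rest}
\[
 \|v-u\|_{H^1}\le K\lambda^{1-3\delta}\le K(T-t)^{(1-3\delta)/2}.
\]
By \eqref{E} and $e(Z)=1$, we have $|E(v)-E(u)-\beta|\le K\lambda(t)$. Letting $t\uparrow T$ gives $E(v)=E(u)+\beta$.

\smallskip
\emph{Uniqueness.} Any solution satisfying \eqref{close} has the mass of $u$ and obeys \eqref{loglog}, so it takes values in $\cO$. It can therefore play the role of $u$. Thus it suffices to show that \eqref{close} and $E(v)=E(u)$ imply $w:=v-u=0$. We take $\delta<\kappa/5$.

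By \eqref{rest}, $\|\nabla w\|_2\le K\lambda^\kappa$. Let $\theta=2d/(d+2)\in[\frac23,1]$. The H\"older and Gagliardo--Nirenberg inequalities give
\[
 \Big|\frac d{dt}\|w\|_2^2\Big|\le C\big(\|u\|_q+\|v\|_q\big)^{p-1}\|w\|_q^2\le C\lambda^{\theta-2}\|w\|_2^{2-\theta}\|\nabla w\|_2^{\theta}.
\]
We integrate from the blow-up time, where $\|w\|_2\to0$. By \eqref{clock},
\[
 \|w\|_2^\theta\le C\int_s^\infty\big(\lambda\|\nabla w\|_2\big)^\theta ds'\le K\lambda^{\theta(1+\kappa)-\delta}.
\]
Hence $\|w\|_t\le K\lambda^{1+\kappa-2\delta}$. In particular $\|w\|_t\le b^{100}$ near $T$.

Now $w$ solves \eqref{lin} with $f=-\mathcal R(w)$. By \eqref{R} and \eqref{local}, $F_n\le Cb_n^{100}\|W_n\|_{H^1}$ for large $n$. By \eqref{E} and \eqref{ea}, $|a^-_{0,n}|\le Cb_n^{40}\|W_n\|_{H^1}$. So Proposition \ref{prop:step} again yields \eqref{improved}, and $\lambda_n^{-2(1+2\delta)}\Sigma_n$ is non-decreasing for large $n$. On the other hand, \eqref{equiv} and \eqref{clock} give
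\[
 \lambda_n^{-2(1+2\delta)}\Sigma_n\le K\lambda_n^{2(\kappa-5\delta)}\to0 .
\]
Thus $W_n=0$ for large $n$, and $v=u$.

By uniqueness, the solution constructed above does not depend on $\delta$. So it satisfies \eqref{close} for every $\kappa<1/2$.
\end{proof}

\end{document}
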